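\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Var}{\operatorname{Var}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal estimation of the value of a constraint satisfaction problem from a random induced subinstance}
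\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many variables of a constraint satisfaction problem must be sampled for the induced subinstance to have nearly the same optimum as the whole. For constraints of arity $r$ over an alphabet of size $q$, let $V$ be the minimum average cost. We show that $k$ random variables estimate $V$ with expected error $O(\sqrt{r^3q\log q/k})$, and also with expected error $\gamma V+O(r^3\log^2q\,\log(2r/\gamma)/(\gamma k))$ for every $\gamma\in(0,1]$. The first bound lowers the sample size for dense MAX-CUT and MAX-$r$-CSP from $O(\eps^{-4})$ to the optimal $O(\eps^{-2})$, and improves the rate in the first sampling lemma for graphons from $k^{-1/4}$ to $k^{-1/2}$. The second proves the conjecture of Bogdanov and Li on graphs that are far from bipartite, with no logarithmic loss. Together with a matching construction, it also shows that the sample size needed to witness that an instance of fixed arity is $\eps$-far from satisfiable is $\Theta(\eps^{-1}\log^2q)$. The analysis uses decoupling, as does the approach to kernel matrices of Mao and Muthukumar (2026). Averaging over random splits of the sample replaces the constant factor that decoupling normally loses by a small additive error.
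\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

A large constraint satisfaction problem (CSP) can be probed by drawing a few variables at random and solving the subinstance that they induce. Here an instance has $n$ variables taking values in $[q]$, and each set of $r$ variables incurs a cost in $[0,1]$ that depends on their values. The \emph{value} of the instance is the least average cost of an assignment. MAX-CUT corresponds to $r=q=2$, with a unit cost for each uncut edge. We ask how many variables must be drawn for the value of the subinstance to be close to that of the instance. One direction is easy, since an optimal assignment remains good on a random subset. The difficulty is overfitting: a subinstance on $k$ variables chooses among $q^k$ assignments after the sample has been seen.

The question has been studied in two forms, estimation and testing. Estimation asks for the value up to an additive error $\eps$. Goldreich, Goldwasser and Ron~\cite{GGR98} showed that $\mathrm{poly}(1/\eps)$ vertices suffice for MAX-CUT. Alon, Fernandez de la Vega, Kannan and Karpinski~\cite{AFKK03} obtained $O(\eps^{-4}\log(1/\eps))$ for Boolean constraints of fixed arity, and the logarithm was removed by Rudelson and Vershynin~\cite{RV07} (for $r=2$) and by Mathieu and Schudy~\cite{MS08}. To our knowledge, the gap between $O(\eps^{-4})$ and the lower bound $\Omega(\eps^{-2})$ has remained open since. The same exponent appears in graph limit theory as the error $k^{-1/4}$ in the first sampling lemma~\cite{BCLSV08}, \cite[Chapter~10]{Lov12}. Versions for sparser instances, under regularity assumptions and with polynomial dependence on the accuracy, appear in~\cite{FS02,BHHS11}.

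Testing asks only that the subinstance be unsatisfiable whenever the value is at least $\eps$. For bipartiteness, Alon and Krivelevich~\cite{AK02} showed that $\tilde O(1/\eps)$ vertices suffice and that $\Omega(1/\eps)$ are needed. General constraints were treated in~\cite{AS03,Soh12}. The best bounds we know of are due to Blais and Seth: $\tilde O(q/\eps)$ for $q$-colorability~\cite{BS23} and $\tilde O(qr^3/\eps)$ for satisfiability~\cite{BS24}. Between testing and estimation lies a conjecture of Bogdanov and Li~\cite{BL10}: if a graph is $\eps$-far from bipartite, then with high probability $\tilde O(1/\eps)$ random vertices induce a subgraph that is $\tilde\Omega(\eps)$-far from bipartite. This was known for maximum degree $O(\eps n)$~\cite{GR10} and for almost regular graphs~\cite{BL10}. In this work we treat all three questions by one argument.

\paragraph{Decoupling.}
For $r=2$, the sampled instance is a kernel matrix: its $(i,j)$ entry is a fixed function, with no regularity, of two i.i.d.\ points $x_i,x_j$. Mao and Muthukumar~\cite{MM26}, building on~\cite{KRM25}, control the discontinuous kernel matrix of a random geometric graph in two steps. They separate out the first-order, vertex-wise effect. They then decouple the two arguments of the kernel, so that conditioning on one argument leaves independent columns.

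We also decouple, but cannot use their inequalities. Classical decoupling~\cite{dlP92} loses a constant factor. This is acceptable when the matrix is an error term, as it is in~\cite{MM26} and in the cut norm estimate of~\cite{RV07}, whereas we must preserve the optimum itself. We therefore decouple the \emph{rounding procedure}. Each split of the sample into two halves produces an assignment of the whole instance, whose analysis involves only independent terms. We average these assignments over all splits. What remains is a vertex-wise effect, namely the dependence of the assignment on the side of the split that contains a given vertex. A label carries at most $\log q$ units of information, so this effect is small for most vertices.

\paragraph{Main contributions.}
Theorem~\ref{thm:main} gives an additive bound, a relative bound and a tail bound, all valid for every instance. The additive bound shows that $O(\eps^{-2})$ variables suffice for estimation at any fixed arity and alphabet size, which is optimal. It also gives the optimal rate $k^{-1/2}$ in the first sampling lemma (Corollary~\ref{cor:cut}).

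The other two bounds show that a sample of $O(r^3\log r\,\log^2q/\eps)$ variables from an instance of value at least $\eps$ typically has value at least $\eps/2$. This proves the Bogdanov--Li conjecture, extends it to all CSPs, and removes its logarithmic factors. For testing satisfiability and colorability, it removes all factors of $\log(1/\eps)$ and reduces the dependence on $q$ from linear to $\log^2q$. Theorem~\ref{thm:lower} shows that $\log^2q$ is the correct order for general constraints.

\paragraph{Related techniques.}
The relative bound uses offset Rademacher averages~\cite{LRS15} and chaining with mutual information~\cite{AAV18}, applied to the symmetrizing signs as in~\cite{SZ20}. Estimating the scales of the chain one at a time loses a logarithm, so we bound their total information by a telescoping sum of entropies. Such sums are familiar from correlation rounding~\cite{RT12} and multilevel diversity coding~\cite{RYH97}. Lemma~\ref{lem:subset} is a special case of the entropy contraction in~\cite{CGM21}. The lower bound is modeled on Merlin--Arthur communication protocols~\cite{AW09,CCMT14}. For independent sets, a robust testing statement in the spirit of~\cite{BL10} was proved by the container method in~\cite{Set25}.

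\paragraph{Organization.}
Section~\ref{sec:setting} defines instances, kernels and the sampling error. Section~\ref{sec:results} describes the rounding procedure, states the results and sketches the proof. Section~\ref{sec:examples} constructs the extremal examples. Section~\ref{sec:proof} derives the main theorem from two technical estimates, which are established in Section~\ref{sec:lemmas}.

\paragraph{Notation.}
We write $[k]=\{1,\dots,k\}$, and $(A)_s$ for the set of ordered $s$-tuples of distinct elements of $A$; the set $(A)_0$ consists of the empty tuple. The symbol $\avg$ denotes a uniform average, and $u_+=\max\{u,0\}$. Entropy, mutual information and relative entropy are denoted by $H$, $I$ and $\KL$, with natural logarithms. The letters $C,c$ stand for positive absolute constants whose values may vary, and $\tilde O,\tilde\Omega$ hide polylogarithmic factors. We always assume $q,r\ge2$.

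\section{Setting and preliminaries}
\label{sec:setting}

\subsection{Instances and kernels}

An \emph{instance} $\cI$ on the variables $[n]$ assigns a cost function $c_e:[q]^e\to[0,1]$ to each $r$-element set $e\subseteq[n]$. Its value is
\[
\val(\cI):=\min_{\sigma\in[q]^n}\ \avg_e\ c_e(\sigma|_e).
\]
Most of the $c_e$ may vanish, so sparse instances are included. For $T\subseteq[n]$, the induced subinstance $\cI[T]$ has the variables $T$ and the costs $c_e$ with $e\subseteq T$. An instance with costs in $\{0,1\}$ is \emph{$\eps$-far from satisfiable} if its value is at least $\eps$. Charging a unit cost for each monochromatic edge gives the distance of a graph from being $q$-colorable, as a fraction of all pairs of vertices.

The proofs take place in an i.i.d.\ version of this model. A \emph{kernel} consists of a finite probability space $(\Omega,\mu)$ and a symmetric function $W:(\Omega\times[q])^r\to[0,1]$. We extend $W$ multilinearly to measures on $\Omega\times[q]$, and an exponent indicates a repeated argument. An \emph{assignment} $f$ gives a probability vector $f(x,\cdot)$ on $[q]$ to each $x\in\Omega$, and defines the measure $\mu_f(x,a):=\mu(x)f(x,a)$. For i.i.d.\ points $x_1,\dots,x_k\sim\mu$ with $k\ge r$, the population value and the sample value are
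\[
V:=\min_f W(\mu_f^{\,r}),
\qquad
V_k:=\min_{\sigma\in[q]^k}\ \avg_{(i_1,\dots,i_r)\in([k])_r}W\bigl((x_{i_1},\sigma_{i_1}),\dots,(x_{i_r},\sigma_{i_r})\bigr).
\]

\subsection{The main goal: Estimation of the value}

\begin{definition}
\label{def:error}
Let $r\le k\le n$, and let $T$ be a uniformly random $k$-element subset of $[n]$. The \emph{sampling error} of $\cI$ is
\[
\err_k(\cI):=\E\bigl|\val(\cI[T])-\val(\cI)\bigr|.
\]
\end{definition}

We seek bounds on $\err_k(\cI)$ that do not depend on $n$. By Markov's inequality, estimation succeeds once the error is a small multiple of $\eps$, and testing succeeds once it is a small multiple of $\val(\cI)$.

\section{Main results}
\label{sec:results}

To rule out overfitting, one must turn an optimal labeling of the sample into a good assignment of the population. The usual method keeps the labels of $t$ sampled variables, extends them greedily, and takes a union bound over the $q^t$ possible outcomes. For fixed $q$, the two errors have orders $t^{-1/2}$ and $(t/k)^{1/2}$, and balancing them gives $k^{-1/4}$. Our procedure uses the labels of half of the sample and takes no union bound over them.

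\subsection{Split-averaged best-response assignment}
\label{sec:rounding}

Let $k\ge2r$, and put $m=\lceil k/2\rceil$ and $\ell=\lfloor k/2\rfloor$. Fix the sample and a labeling $\sigma$ attaining $V_k$, and write $z_i=(x_i,\sigma_i)$ and $z_J=(z_j)_{j\in J}$. Given $\delta\in[0,1]$, define the weights
\[
w_s:=(1+\delta)^{2s},\qquad w:=\sum_{s=0}^{r-1}w_s .
\]
For an $m$-element set $S\subseteq[k]$ and an assignment $f$, let
\begin{equation}
\label{eq:field}
h_{S,f}(x,a):=\sum_{s=0}^{r-1}\frac{w_s}{w}\ \avg_{J\in([k]\setminus S)_s}W\bigl(z_J,(x,a),\mu_f^{\,r-1-s}\bigr).
\end{equation}
This is the cost of giving $x$ the label $a$ when its partners come partly from the labeled sample outside $S$ and partly from the population. We choose assignments $f_S$ and $f$ such that
\begin{equation}
\label{eq:fixed-point}
f=\avg_S f_S,
\qquad
f_S(x,\cdot)\text{ is supported on the minimizers of }h_{S,f}(x,\cdot)\text{ for all }S,x.
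\end{equation}
Such a choice exists. Indeed, the families $(f_S)_S$ form a product of simplices. Map each family to the set of families that satisfy the support condition with respect to its average. The values of this map are nonempty and convex, and its graph is closed because $h_{S,f}$ is continuous in $f$. Kakutani's theorem gives a fixed point. The assignment $f$ serves only the analysis; the estimator is the value of the subinstance.

\subsection{Sampling guarantee}

\begin{theorem}
\label{thm:main}
For every instance $\cI$, every $r\le k\le n$ and every $\gamma\in(0,1]$,
\begin{align}
\err_k(\cI)&\le C\sqrt{\frac{r^3q\log q}{k}},
\label{eq:additive}\\
\err_k(\cI)&\le\gamma\val(\cI)+\frac{Cr^3\log^2q\,\log(2r/\gamma)}{\gamma k}.
\label{eq:relative}
\end{align}
Moreover, with $T$ as in Definition~\ref{def:error},
\begin{equation}
\Pp\Bigl\{\val(\cI[T])\le\tfrac12\val(\cI)\Bigr\}
\le2\exp\Bigl(-\frac{c\,k\val(\cI)}{r^3\log r\,\log^2q}\Bigr).
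\label{eq:tail}
\end{equation}
The bounds \eqref{eq:additive} and \eqref{eq:relative} also hold for every kernel, with $\E|V_k-V|$ and $V$ in place of $\err_k(\cI)$ and $\val(\cI)$.
\end{theorem}

By \eqref{eq:additive}, a sample of size $O(\eps^{-2})$ gives additive error $\eps$ for fixed $q$ and $r$. No estimator based on a random induced subgraph does better for MAX-CUT. If the graph is a clique on a fraction $p\in[1/3,2/3]$ of the vertices together with isolated vertices, then estimating its maximum cut amounts to estimating the bias $p$ of a coin.

By \eqref{eq:relative}, a sample of size
\begin{equation}
\label{eq:relative-size}
O\Bigl(\frac{r^3\log^2q\,\log(2r/\gamma)}{\gamma^2\val(\cI)}\Bigr)
\end{equation}
gives relative error $\gamma$. The bound is also informative for sparse graphs. In a graph of edge density $p$, the maximum cut has density $p-\val(\cI)\ge p/2$. Applying \eqref{eq:relative} to $\cI$, and to the instance that charges every edge, shows that $O(\log(2/\gamma)/(\gamma^2p))$ vertices estimate the maximum cut with relative error $\gamma$. No assumption on the degrees is needed.

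By \eqref{eq:tail}, if a graph is $\eps$-far from bipartite, then $k$ random vertices induce a subgraph that is $(\eps/2)$-far from bipartite with probability at least $1-2e^{-c\eps k}$. This proves the conjecture of~\cite{BL10}. Bogdanov and Li showed that their conjecture yields a one-sided bipartiteness tester with running time $O(\eps^{-2+c})$, while nonadaptive testers need $\Omega(\eps^{-2})$ queries~\cite{BT04}. Their conclusion that adaptivity helps thus becomes unconditional.

For the next consequence, let $U:[0,1]^2\to[-1,1]$ be symmetric and measurable, with cut norm $\|U\|_\square=\sup_{A,B}|\int_{A\times B}U|$. For i.i.d.\ uniform points $x_1,\dots,x_k\in[0,1]$, let
\[
\|U_k\|_\square:=\frac1{k^2}\max_{A,B\subseteq[k]}\Bigl|\sum_{i\in A,\,j\in B,\,i\ne j}U(x_i,x_j)\Bigr|.
\]

\begin{corollary}
\label{cor:cut}
For all $k\ge2$, we have $\E\bigl|\|U_k\|_\square-\|U\|_\square\bigr|\le C/\sqrt k$.
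\end{corollary}

The indicator of $[0,1/2]^2$ shows that this rate is optimal. Our last result concerns the dependence on the alphabet.

\begin{theorem}
\label{thm:lower}
Let $N=\lfloor\log_2q\rfloor$ and $V\in(0,1/8]$. Each of the following holds for some $\{0,1\}$-valued kernel with $r=2$, alphabet $[q]$ and population value $V$.
\begin{enumerate}
\item[(i)] For all $k\ge2$, we have $V-\E V_k\ge V/\sqrt{1+12kV/N^2}$.
\item[(ii)] For all $2\le k\le cN^2/V$, we have $\Pp\{V_k=0\}\ge3/4$.
\end{enumerate}
\end{theorem}

These kernels give instances as follows. Take $n$ variables, each with a type in $\Omega$, such that the type frequencies tend to $\mu$, and read the costs from $W$. As $n\to\infty$, the value tends to $V$ and the sampled types become i.i.d. Part~(ii) and \eqref{eq:tail} therefore show that, for fixed $r$ and small $\eps$, the sample size needed to witness that an instance is $\eps$-far from satisfiable is $\Theta(\eps^{-1}\log^2q)$. In particular, no subsampling bound of the form $\mathrm{poly}(1/\eps)\log q$ holds for all instances. By part~(i), relative error $\gamma\le1/2$ requires $k\ge N^2/(16\gamma^2V)$, so \eqref{eq:relative-size} is optimal for fixed $r$ up to the factor $\log(2/\gamma)$.

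We do not know whether that factor is needed in general; \eqref{eq:additive} removes it when $q$ and the value are constants. We also make no claim of optimality for the dependence on $r$, or for the dependence on $q$ in the special case of coloring.

\subsection{Proof sketch}

\paragraph{Reduction to independent terms.}
The main task is to bound the bias $V-\E V_k$. We pass from the population cost of $f$ to the sample cost of $\sigma$ by replacing the $r$ arguments of $W$ one at a time. Two errors arise.
\begin{enumerate}
\item In a term that involves the sampled points $z_J$, we replace $f$ by the average of those $f_S$ for which $S$ avoids $J$. Lemma~\ref{lem:split} controls this vertex-wise effect.
\item We compare the population mean of $\min_a h_{S,f}(\cdot,a)$ with its mean over the points in $S$. Given the points outside $S$, this function lies in a fixed class, and the points in $S$ are i.i.d. Proposition~\ref{prop:response} bounds the difference uniformly over the class.
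\end{enumerate}
The weights $w_s$ make the resulting inequalities telescope.

\paragraph{Uniform control of best responses.}
The additive estimate follows from Gaussian comparison. For the relative estimate, we approximate a best-response function by sampling $t$ labeled partners, for $t=1,2,4,\dots$. Such a list can carry information of order $t$, and summing over the scales would cost a logarithm. We instead use a second list, drawn from the posterior given the first. It is equally accurate up to a constant, but carries only the information that two lists have in common. After division by $t$, these common parts have a bounded sum over all scales (Lemma~\ref{lem:redundancy}).

\section{Extremal examples}
\label{sec:examples}

This section proves Theorem~\ref{thm:lower}. We identify labels with vectors in $\F_2^N$ through a fixed surjection $[q]\to\F_2^N$.

\paragraph{The construction.}
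Choose $\alpha\in(0,1/2]$ with $\alpha(1-\alpha)/2=V$, so that $\alpha\le4V$. Fix a nonempty set $\cU\subseteq\F_2^N\setminus\{0\}$. The space $\Omega$ consists of \emph{equations} $(i,u,\beta)\in[N]\times\cU\times\F_2$, which share the mass $\alpha$ equally, and \emph{checks} $y\in\F_2^N$, which share the mass $1-\alpha$ equally. An equation $(i,u,\beta)$ with label $a$ and a check $y$ with label $b$ have cost $0$ if
\[
\ip au=\beta\quad\text{and}\quad\ip ay=b_i,
\]
and cost $1$ otherwise. Two points of the same kind have cost $0$.

Fix any assignment of the checks, and give $(i,u,0)$ and $(i,u,1)$ the labels $a$ and $a'$. Their expected costs against a random check sum to at least $1/2$. Indeed, either one label fails its own equation, or $a\ne a'$, in which case $\ip ay\ne\ip{a'}y$ for half of all $y$. Every assignment therefore costs at least $2\alpha(1-\alpha)/4=V$.

Conversely, a matrix $M\in\F_2^{N\times N}$ with rows $M_i$ defines the following assignment. A check $y$ receives $My$. An equation $(i,u,\beta)$ receives $M_i$ if $\ip{M_i}u=\beta$, and then its cost is $0$. Otherwise it receives $M_i+d_u$ for a fixed vector $d_u$ with $\ip{d_u}u=1$, and then it conflicts with half of the checks. Half of the equations are of each kind, so the population value is exactly $V$.

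\paragraph{Estimation.}
Let $\cU$ be the standard basis $e_1,\dots,e_N$. Choose $M_{ij}$ to be a majority value of $\beta$ among the sampled equations $(i,e_j,\beta)$, with ties resolved as $0$. Condition on $x_k$ being a check. Then $M$ is determined by the other $k-1$ points and is independent of $x_k$. Among those points, the number of equations with a given pair $(i,j)$ has mean $\lambda=(k-1)\alpha/N^2$. Let $D$ be the number of them with $\beta=1$ minus the number with $\beta=0$. The expected size of the minority is $(\lambda-\E|D|)/2$. Evaluating the expected cost of the pair $(x_1,x_k)$ gives
\[
\E V_k\le2(1-\alpha)\cdot\frac12\cdot\frac{N^2(\lambda-\E|D|)}{2(k-1)}
=V\Bigl(1-\frac{\E|D|}{\lambda}\Bigr).
\]
Since $\E D^2=\lambda$ and $\E D^4\le\lambda+3\lambda^2$, H\"older's inequality yields
$\E|D|\ge(\E D^2)^{3/2}/(\E D^4)^{1/2}\ge\lambda/\sqrt{1+3\lambda}$.
Part~(i) follows from $\lambda\le4kV/N^2$.

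\paragraph{Testing.}
Let $\cU=\F_2^N\setminus\{0\}$. If, for each $i$, the vectors $u$ of the sampled equations with index $i$ are linearly independent, then some $M$ satisfies all sampled equations, and $V_k=0$. The number $n_i$ of sampled equations with index $i$ is binomial with parameters $k$ and $\alpha/N$. Given $n_i$, the probability of a linear dependence is at most $\sum_{j<n_i}2^j/(2^N-1)=(2^{n_i}-1)/(2^N-1)$. For $k\le cN^2/V$ we have $\E2^{n_i}\le e^{k\alpha/N}\le e^{4cN}$. Hence
\[
\Pp\{V_k>0\}\le\frac{N(e^{4cN}-1)}{2^N-1}\le\frac{4cN^2e^{4cN}}{2^N-1},
\]
which is at most $1/4$ for all $N\ge1$ when $c$ is small enough. This proves part~(ii).\qed

\section{Proof of the main result}
\label{sec:proof}

For suitable constants, all bounds in Theorem~\ref{thm:main} and in Proposition~\ref{prop:bias} below are trivial when $k<r^2$. We therefore assume $k\ge r^2\ge2r$.

\subsection{Bias of the sample value}

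\begin{proposition}
\label{prop:bias}
For every kernel and every $\gamma\in(0,1]$,
\[
V-\E V_k\le\min\biggl\{C\sqrt{\frac{r^3q\log q}{k}},\ \ \gamma V+\frac{Cr^3\log^2q\,\log(2r/\gamma)}{\gamma k}\biggr\}.
\]
\end{proposition}

\begin{proof}
Fix $\delta\in[0,1]$ and the sample, and take $f$ and $f_S$ from \eqref{eq:fixed-point}. For $J\in([k])_s$ with $s<r$, let $f^J$ be the average of $f_S$ over the sets $S$ disjoint from $J$. Define
\[
\Phi_s:=\avg_{J\in([k])_s}W\bigl(z_J,\mu_f^{\,r-s}\bigr)\quad(0\le s\le r),
\qquad
\tilde\Phi_s:=\avg_{J\in([k])_s}W\bigl(z_J,\mu_{f^J},\mu_f^{\,r-1-s}\bigr)\quad(0\le s<r).
\]
Then $\Phi_0\ge V$ and $\Phi_r=V_k$.

\paragraph{Removing the vertex-wise effect.}
Since $0\le W\le1$, Lemma~\ref{lem:split} gives, for $s<r$,
\begin{equation}
\label{eq:first-order}
\Phi_s-(1+\delta)\tilde\Phi_s
\le\sum_x\mu(x)\avg_{J\in([k])_s}\sum_a\bigl(f(x,a)-(1+\delta)f^J(x,a)\bigr)_+
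\le A_\delta,
\end{equation}
where $A_0:=\sqrt{r\log q/\ell}$ and $A_\delta:=2r\log q/(\delta\ell)$ for $\delta>0$.

\paragraph{Decoupling.}
Put $g_S(x):=\min_ah_{S,f}(x,a)$ and
\[
R_S:=\sum_x\mu(x)g_S(x)-(1+\delta)\avg_{i\in S}g_S(x_i).
\]
Choose $S$ uniformly, and then choose $J\in([k]\setminus S)_s$ and $i\in S$ uniformly and independently. The tuple $(J,i)$ is uniform in $([k])_{s+1}$, and given $J$, the set $S$ is uniform among those disjoint from $J$. Because $f_S$ is supported on minimizers, \eqref{eq:field} gives
\begin{align*}
w\avg_S\sum_x\mu(x)g_S(x)&=w\avg_S\sum_{x,a}\mu_{f_S}(x,a)\,h_{S,f}(x,a)=\sum_{s<r}w_s\tilde\Phi_s,\\
w\avg_S\avg_{i\in S}g_S(x_i)&\le w\avg_S\avg_{i\in S}h_{S,f}(z_i)=\sum_{s<r}w_s\Phi_{s+1}.
\end{align*}
Combining these relations with \eqref{eq:first-order}, we obtain
\[
\sum_{s<r}w_s\Phi_s\le(1+\delta)^2\sum_{s<r}w_s\Phi_{s+1}+wA_\delta+(1+\delta)w\avg_SR_S.
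\]
As $(1+\delta)^2w_s=w_{s+1}$, the terms $\Phi_1,\dots,\Phi_{r-1}$ cancel. Thus, for every sample,
\begin{equation}
\label{eq:telescoped}
V\le(1+\delta)^{2r}V_k+wA_\delta+(1+\delta)w\avg_SR_S.
\end{equation}

\paragraph{Controlling the decoupled term.}
Fix $S$ and condition on $(x_j)_{j\notin S}$. Let $\cY$ be the set of tuples
\[
y=(s,J,u_1,\dots,u_{r-1-s}),\qquad 0\le s<r,\quad J=(j_1,\dots,j_s)\in([k]\setminus S)_s,\quad u_l\in\Omega.
\]
Let $\nu$ be the law on $\cY$ under which $s$ has probability $w_s/w$, the tuple $J$ is uniform, and the $u_l$ are i.i.d.\ with law $\mu$. For $b\in\cB:=[q]^{r-1}$, set
\[
K(x,a,y,b):=W\bigl((x_{j_1},b_1),\dots,(x_{j_s},b_s),(x,a),(u_1,b_{s+1}),\dots,(u_{r-1-s},b_{r-1})\bigr).
\]
Neither $\nu$ nor $K$ depends on the points in $S$. Let $v(y,\cdot)$ be the law on $\cB$ whose first $s$ coordinates equal $\sigma_{j_1},\dots,\sigma_{j_s}$ and whose other coordinates are independent with laws $f(u_l,\cdot)$. Then
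\[
g_S(x)=\min_a\sum_{y,b}\nu(y)v(y,b)K(x,a,y,b).
\]
Although $v$ depends on the entire sample, Proposition~\ref{prop:response} is uniform in $v$. Using $\log|\cB|\le r\log q$, it gives
\[
\E R_S\le C\sqrt{\frac{rq\log q}{k}}\quad\text{if }\delta=0,
\qquad
\E R_S\le\frac{Cr\log^2q\,\log(2/\delta)}{\delta k}\quad\text{if }\delta>0.
\]

\paragraph{Error assembly.}
Take expectations in \eqref{eq:telescoped}. For $\delta=0$ we have $w=r$, and the first bound follows. For $\delta=\gamma/(4r)$ we have $(1+\delta)^{2r}\le e^{\gamma/2}\le1+\gamma$ and $w\le2r$, so
\[
V\le(1+\gamma)\E V_k+\frac{Cr^3\log^2q\,\log(2r/\gamma)}{\gamma k}.
\]
Labeling the sample by an optimal population assignment shows that $\E V_k\le V$, and the second bound follows.
\end{proof}

\subsection{From bias to sampling error}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first treat kernels. Label the sampled points independently according to an optimal population assignment, and let $Z$ be the resulting average cost. Then $Z\ge V_k$, and $Z$ is a $U$-statistic of order $r$ with mean $V$. The variance of such a statistic is at most $r/k$ times that of one summand~\cite{Hoe48}, so $\Var Z\le rV/k$. Consequently,
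\begin{equation}
\label{eq:absolute}
\E|V_k-V|\le\E(Z-V_k)+\E|Z-V|\le V-\E V_k+\sqrt{rV/k}.
\end{equation}
The last term is at most $\sqrt{r/k}$ and at most $\gamma V/2+r/(2\gamma k)$. Proposition~\ref{prop:bias}, applied with $\gamma/2$, now gives \eqref{eq:additive} and \eqref{eq:relative} for kernels.

\paragraph{Sampling without replacement.}
Given an instance $\cI$, let $\mu$ be uniform on $\Omega=[n]$. Let $W$ equal $c_e$ on tuples of distinct variables forming the set $e$, and let it vanish on all other tuples. Then $V=\theta\val(\cI)$, where $\theta$ is the probability that $r$ i.i.d.\ variables are distinct. Since $n\ge r^2$, we have $\theta\ge1/2$.

We couple the two kinds of sample. Draw $x_1,\dots,x_k$ i.i.d., and enlarge $\{x_1,\dots,x_k\}$ uniformly at random to a set $T$ of size $k$. By symmetry, $T$ is uniform and independent of the pattern of repetitions among the $x_i$. Given $T$, any $r$ of the $x_i$ are therefore distinct with probability $\theta$, and in that case they are uniform in $(T)_r$. Labeling the $x_i$ by an optimal assignment of $\cI[T]$ shows that
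\begin{equation}
\label{eq:coupling}
\E[V_k\mid T]\le\theta\val(\cI[T]).
\end{equation}
Define $Z$ from an optimal deterministic assignment of $\cI$, and let $Z_T\ge\val(\cI[T])$ be the average cost of this assignment on $\cI[T]$. The same reasoning gives $\E[Z\mid T]=\theta Z_T$. Hence
\[
\theta\err_k(\cI)\le\theta\,\E\bigl[Z_T-\val(\cI[T])\bigr]+\E|\theta Z_T-V|\le V-\E V_k+\sqrt{rV/k}.
\]
The right side is the quantity bounded after \eqref{eq:absolute}. Dividing by $\theta$ proves \eqref{eq:additive} and \eqref{eq:relative}.

\paragraph{The tail bound.}
We may assume $V>0$. Let $k_0=\lceil C_1r^3\log r\,\log^2q/V\rceil$ for a large absolute constant $C_1$. Proposition~\ref{prop:bias} with $\gamma=1/8$ gives $\E V_{k_0}\ge3V/4$, and comparison with $Z$ gives $\E V_{k_0}^2\le V^2+rV/k_0\le2V^2$.

Suppose that $p:=\lfloor k/k_0\rfloor\ge1$. The cost of a labeling of the sample is the average of its costs on the subsamples of size $k_0$. Thus $V_k$ is at least the average of the values of these subsamples. As in~\cite{Hoe63}, this average equals the average, over all permutations of $[k]$, of the mean value of $p$ disjoint consecutive blocks. The values of the blocks are independent copies of $V_{k_0}$. For $\lambda>0$, we use \eqref{eq:coupling}, Jensen's inequality, and $e^{-u}\le1-u+u^2/2$ for $u\ge0$ to get
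\[
\E e^{-\lambda\theta\val(\cI[T])}\le\E e^{-\lambda V_k}\le\bigl(\E e^{-\lambda V_{k_0}/p}\bigr)^p
\le\exp\Bigl(-\frac{3\lambda V}4+\frac{\lambda^2V^2}{p}\Bigr).
\]
Markov's inequality with $\lambda=p/(8V)$ bounds the probability in \eqref{eq:tail} by $e^{-p/64}\le2e^{-k/(64k_0)}$. The last expression exceeds $1$ when $k<k_0$, so it is a valid bound for every $k$. Since $V\ge\val(\cI)/2$, this proves \eqref{eq:tail}.
\end{proof}

\subsection{From values to cut norms}

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
Replacing $U$ by $U'$ changes the left side by at most $2\int|U-U'|$. We may therefore assume that $U$ is a step function, and take $\Omega$ to be its set of steps. Use the four labels $(a,b)\in\{0,1\}^2$ and the two kernels
\[
W^\pm\bigl((x,(a,b)),(x',(a',b'))\bigr):=\frac12\mp\frac14U(x,x')(ab'+a'b).
\]
Here $a$ and $b$ record membership in $A$ and $B$. The corresponding values satisfy
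\[
\|U\|_\square=\max_\pm\,(1-2V^\pm),
\qquad
\|U_k\|_\square=\frac{k-1}{k}\max_\pm\,(1-2V_k^\pm).
\]
The claim follows by applying the kernel form of \eqref{eq:additive} to $W^+$ and $W^-$.
\end{proof}

\section{Technical lemmas}
\label{sec:lemmas}

\subsection{Standard inequalities}

For probability vectors $p,p'$ on a finite set and a function $F$ with values in $[-\infty,\infty)$ that is finite on the support of $p'$, we use the variational inequality
\begin{equation}
\label{eq:dv}
\E_{p'}F\le\KL(p'\|p)+\log\E_pe^F,
\end{equation}
together with the Pinsker and Hellinger bounds
\begin{equation}
\label{eq:pinsker}
\sum_a(p_a-p'_a)_+\le\sqrt{\KL(p'\|p)},
\qquad
\sum_a\bigl(\sqrt{p_a}-\sqrt{p'_a}\bigr)^2\le\KL(p'\|p).
\end{equation}
If $\bar Y$ is the average of $t$ i.i.d.\ variables in $[0,1]$ with mean $h>0$, then Chernoff's bound states that
\begin{equation}
\label{eq:chernoff}
\Pp\{\bar Y\le h-u\}\le e^{-tu^2/(2h)},\qquad u\ge0.
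\end{equation}
Finally, the Sudakov--Fernique inequality states that centered Gaussian processes with $\E(X_v-X_{v'})^2\le\E(Y_v-Y_{v'})^2$ for all $v,v'$ satisfy $\E\sup_vX_v\le\E\sup_vY_v$. General references are~\cite{BLM13,Ver18}.

\subsection{Vertex-wise effect of the split}

\begin{lemma}
\label{lem:split}
Let $k=m+\ell$ and $0\le s\le\ell$. For each $m$-element set $S\subseteq[k]$, let $p_S$ be a probability vector on $[q]$. Let $p$ be the average of all $p_S$, and let $p^J$ be their average over the sets disjoint from $J$. Then
\[
\avg_{J\in([k])_s}\sum_a\bigl(p(a)-(1+\delta)p^J(a)\bigr)_+\le
\begin{cases}
\sqrt{s\log q/\ell},&\delta=0,\\[2pt]
2s\log q/(\delta\ell),&0<\delta\le1.
\end{cases}
\]
\end{lemma}

\begin{proof}
Choose $S$ uniformly, and then independently draw $a\sim p_S$ and a uniform $J\in([k]\setminus S)_s$. The law of $a$ is $p$, and its conditional law given $J$ is $p^J$. Lemma~\ref{lem:subset} below gives
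\[
\avg_J\KL(p^J\|p)=I(a;J)\le\frac s\ell\log q.
\]
For $\delta=0$, apply the first bound in \eqref{eq:pinsker} and Jensen's inequality. For $\delta>0$, apply the second bound together with
\[
\bigl(u-(1+\delta)u'\bigr)_+\le(1+\delta^{-1})\bigl(\sqrt u-\sqrt{u'}\bigr)^2,\qquad u,u'\ge0,
\]
which follows from $(\alpha+\beta)^2\le(1+\delta)\alpha^2+(1+\delta^{-1})\beta^2$.
\end{proof}

\begin{lemma}
\label{lem:subset}
Let $R$ be a uniform $\ell$-element subset of $[k]$, and let $j_1,\dots,j_\ell$ be a uniform ordering of $R$. Let $a\in[q]$ be conditionally independent of the ordering given $R$. Then $I(a;j_1,\dots,j_s)\le(s/\ell)\log q$ for $0\le s\le\ell$.
\end{lemma}

\begin{proof}
We first show that $\ell\,I(a;j_1)\le I(a;R)$. Fix a value of $a$, and put $u_i=k\,\Pp\{j_1=i\mid a\}$. The $u_i$ have average $1$, so Maclaurin's inequality gives $\avg_{|R|=\ell}\prod_{i\in R}u_i\le1$. By \eqref{eq:dv}, the relative entropy of the conditional law of $R$ with respect to the uniform law is at least
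\[
\E\Bigl[\sum_{i\in R}\log u_i\Bigm|a\Bigr]=\ell\,\E[\log u_{j_1}\mid a].
\]
Averaging over $a$ proves the claim.

Now let $\varphi(s)=I(a;j_1,\dots,j_s)$, so that $\varphi(0)=0$ and $\varphi(\ell)=I(a;R)\le\log q$. Given $j_1,\dots,j_s$ with $s<\ell$, the rest of $R$ is a uniform $(\ell-s)$-element subset of the remaining indices. Applying the claim conditionally and using the chain rule, we find
\[
(\ell-s)\bigl(\varphi(s+1)-\varphi(s)\bigr)\le\varphi(\ell)-\varphi(s).
\]
Induction on $s$ gives $\varphi(\ell)-\varphi(s)\ge(1-s/\ell)\varphi(\ell)$, as required.
\end{proof}

\subsection{Uniform bounds for best responses}

Let $(\cY,\nu)$ be a finite probability space, let $\cB$ be a set of size $B\ge2$, and let $K:\Omega\times[q]\times\cY\times\cB\to[0,1]$. A \emph{strategy} $v$ gives a probability vector $v(y,\cdot)$ on $\cB$ to each $y\in\cY$. Define
\[
h_v(x,a):=\sum_{y,b}\nu(y)v(y,b)K(x,a,y,b),
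\qquad
g_v(x):=\min_{a\in[q]}h_v(x,a).
\]
The following bounds do not depend on the size of $\cY$.

\begin{proposition}
\label{prop:response}
For i.i.d.\ points $x_1,\dots,x_m\sim\mu$,
\[
\E\sup_v\Bigl[\sum_x\mu(x)g_v(x)-\frac{1+\delta}m\sum_{i=1}^mg_v(x_i)\Bigr]\le
\begin{cases}
C\sqrt{q\log B/m},&\delta=0,\\[2pt]
C\log q\,\log B\,\log(2/\delta)/(\delta m),&0<\delta\le1.
\end{cases}
\]
\end{proposition}

\begin{proof}
By Jensen's inequality, we may replace the population mean by the mean over an independent sample $x'_1,\dots,x'_m$. Write
\[
g_v(x'_i)-(1+\delta)g_v(x_i)
=\Bigl(1+\frac\delta2\Bigr)\bigl(g_v(x'_i)-g_v(x_i)\bigr)-\frac\delta2\bigl(g_v(x'_i)+g_v(x_i)\bigr).
\]
Exchanging $x_i$ and $x'_i$ at random multiplies the first term by a uniform sign $\xi_i$ and preserves the second. After separating the two samples, we see that the left side in the proposition is at most
\begin{equation}
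\label{eq:symmetrized}
\frac{2+\delta}{m}\,\E\sup_v\sum_{i=1}^m(\xi_i-\eta)g_v(x_i),
\qquad\eta:=\frac{\delta}{2+\delta}.
\end{equation}

Suppose that $\delta=0$, and condition on the points. By Jensen's inequality, replacing the signs by standard Gaussians costs at most a factor $\sqrt{\pi/2}$. Moreover,
\[
\bigl(g_v(x)-g_{v'}(x)\bigr)^2\le\sum_a\bigl(h_v(x,a)-h_{v'}(x,a)\bigr)^2 .
\]
With independent standard Gaussians $\zeta_i$ and $\zeta_{ia}$, the Sudakov--Fernique inequality thus gives
\[
\E\sup_v\sum_i\zeta_ig_v(x_i)
\le\E\sup_v\sum_{i,a}\zeta_{ia}h_v(x_i,a)
=\sum_y\nu(y)\,\E\max_{b}\sum_{i,a}\zeta_{ia}K(x_i,a,y,b).
\]
Each maximum is over $B$ centered Gaussians of variance at most $mq$, so its mean is at most $\sqrt{2mq\log B}$. This proves the first bound.

If $\delta>0$, then $\delta/3\le\eta\le1/3$, and the second bound follows from \eqref{eq:symmetrized} and Proposition~\ref{prop:offset} below.
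\end{proof}

\subsection{Chaining over all scales}

\begin{proposition}
\label{prop:offset}
Fix $x_1,\dots,x_m\in\Omega$ and $\eta\in(0,1/3]$, and let $\xi$ be uniform in $\{-1,1\}^m$. Then
\[
\E\sup_v\sum_{i=1}^m(\xi_i-\eta)g_v(x_i)\le\frac{C\log q\,\log B\,\log(2/\eta)}{\eta}.
\]
\end{proposition}

\begin{proof}
For each $\xi$, fix a maximizing strategy $v(\xi)$, and put $G_i:=g_{v(\xi)}(x_i)$ and $L:=1+\log q$. A \emph{list of length $t$ from $v$} is a sequence $D=((y_l,b_l))_{l\le t}$ of i.i.d.\ pairs with law $\nu(y)v(y,b)$. It defines the estimate
\begin{equation}
\label{eq:list-estimate}
\hat g_D(x):=\frac1t\Bigl(\min_{a}\sum_{l=1}^tK(x,a,y_l,b_l)-1\Bigr)_+ .
\end{equation}

\paragraph{Construction of the chain.}
For each $j\ge0$, put $t_j=2^j$ and generate a Markov chain
\begin{equation}
\label{eq:chain}
\xi\longrightarrow D_j\longrightarrow\xi^{(j)}\longrightarrow D'_j .
\end{equation}
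Here $D_j$ is a list of length $t_j$ from $v(\xi)$. The vector $\xi^{(j)}$ is a fresh draw from the conditional law of $\xi$ given $D_j$, and $D'_j$ is a fresh list of length $t_j$ from $v(\xi^{(j)})$. The chains for different $j$ are conditionally independent given $\xi$. By construction, the pairs $(\xi,D_j)$, $(\xi^{(j)},D_j)$ and $(\xi^{(j)},D'_j)$ have the same law.

Let $G_{ij}:=\hat g_{D'_j}(x_i)$ and $e_{ij}:=\hat g_{D_j}(x_i)-G_i$. Then
\begin{equation}
\label{eq:three-terms}
G_{ij}-G_i=\bigl(\hat g_{D'_j}-g_{v(\xi^{(j)})}\bigr)(x_i)+\bigl(g_{v(\xi^{(j)})}-\hat g_{D_j}\bigr)(x_i)+e_{ij},
\end{equation}
and the absolute value of each of the three terms has the law of $|e_{ij}|$. Lemma~\ref{lem:accuracy} shows that $G_{ij}\to G_i$ in mean as $j\to\infty$. Also, $G_{i0}=0$ because $K\le1$. With $\Delta_{ij}:=G_{i,j+1}-G_{ij}$, it follows that
\[
\E\sum_i\xi_iG_i=\sum_{j\ge0}\E\sum_i\xi_i\Delta_{ij}.
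\]

Fix $\kappa\in(0,1]$, and set
\[
\lambda_j:=\frac{\kappa t_j}{L},\qquad\omega_j(u):=\min\{\lambda_ju^2,|u|\},\qquad I_j:=I(\xi;D'_j).
\]
The increments $\Delta_{ij}$ are functions of $(D'_j,D'_{j+1})$. These two lists are conditionally independent given $\xi$, so $I(\xi;D'_j,D'_{j+1})\le I_j+I_{j+1}$. Apply \eqref{eq:dv} to the conditional law of $\xi$ given the two lists, with the uniform law as reference and $F(\xi)=\lambda_j\sum_i\xi_i\Delta_{ij}$. Since $\log\cosh u\le\min\{u^2,|u|\}$, averaging over the lists and summing over $j$ yields
\begin{equation}
\label{eq:chaining}
\E\sum_i\xi_iG_i\le\sum_{j\ge0}\frac{I_j+I_{j+1}}{\lambda_j}+\sum_i\sum_{j\ge0}\E\,\omega_j(\Delta_{ij}).
\end{equation}

\paragraph{The information terms.}
By Lemma~\ref{lem:redundancy}, the first sum in \eqref{eq:chaining} is at most
\[
\frac{3L}{\kappa}\sum_{j\ge0}\frac{I_j}{t_j}\le\frac{6L\log B}{\kappa}.
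\]

\paragraph{The increment terms.}
By \eqref{eq:three-terms}, $\Delta_{ij}$ is a sum of six terms. In absolute value, three have the law of $|e_{ij}|$ and three have the law of $|e_{i,j+1}|$. We have $\omega_j(u_1+\dots+u_6)\le36\sum_l\omega_j(u_l)$ and $\omega_j\le\omega_{j+1}$, so
\[
\sum_j\E\,\omega_j(\Delta_{ij})\le216\sum_j\E\,\omega_j(e_{ij}).
\]
Condition on $\xi$. If $G_i=0$, then all $e_{ij}$ vanish by Lemma~\ref{lem:accuracy}. Otherwise, put $\rho_j:=t_jG_i/L$. The same lemma gives
\[
\E[\omega_j(e_{ij})\mid\xi]
\le\min\Bigl\{\lambda_j\E[e_{ij}^2\mid\xi],\ \E[e_{ij}^2\mid\xi]^{1/2}\Bigr\}
\le7G_i\min\bigl\{\kappa\rho_j,\ \kappa,\ \rho_j^{-1/2}\bigr\}.
\]
The numbers $\rho_j$ double at each step. Over the ranges $\rho_j\le1$ and $\rho_j>\kappa^{-2}$, the last minimum is bounded by geometric series with sums at most $C\kappa$. The range between them contains at most $1+2\log_2(1/\kappa)$ indices, each contributing at most $\kappa$. Hence $\sum_j\E\,\omega_j(e_{ij})\le C\kappa\log(2/\kappa)\,\E G_i$.

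\paragraph{Choice of $\kappa$.}
Substituting both estimates into \eqref{eq:chaining} gives, for an absolute constant $C_0$,
\[
\E\sum_i\xi_iG_i\le\frac{6L\log B}{\kappa}+C_0\kappa\log(2/\kappa)\sum_i\E G_i .
\]
Take $\kappa=c\eta/\log(2/\eta)$ with $c$ small enough that $C_0\kappa\log(2/\kappa)\le\eta$. Moving the last sum to the left and using $L\le3\log q$ proves the proposition.
\end{proof}

We finish with the two lemmas used above.

\begin{lemma}
\label{lem:redundancy}
The chains \eqref{eq:chain} satisfy $\sum_{j\ge0}I(\xi;D'_j)/t_j\le2\log B$.
\end{lemma}

\begin{proof}
For a list of length $t$ from $v(\xi)$, with $\xi$ uniform, let
\[
H_t:=H(b_1,\dots,b_t\mid y_1,\dots,y_t).
\]
Then $H_t\ge0$ and $H_1\le\log B$. The $y_l$ are i.i.d.\ with law $\nu$ whatever the value of $\xi$, so the entropy of the whole list is $tH(\nu)+H_t$.

The vector $\xi^{(j)}$ is uniform, and given it, $D_j$ and $D'_j$ are independent lists from $v(\xi^{(j)})$. Their concatenation therefore has the law of a list of length $2t_j$. Data processing along \eqref{eq:chain} gives
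\[
I(\xi;D'_j)\le I(D_j;D'_j)=2H_{t_j}-H_{t_{j+1}}
=2t_j\Bigl(\frac{H_{t_j}}{t_j}-\frac{H_{t_{j+1}}}{t_{j+1}}\Bigr).
\]
After division by $t_j$, the right side telescopes, and every partial sum is at most $2H_1$.
\end{proof}

\begin{lemma}
\label{lem:accuracy}
Fix a strategy $v$ and a point $x$, and let $g=g_v(x)$ and $L=1+\log q$. For a list $D$ of length $t$ from $v$, the estimate \eqref{eq:list-estimate} satisfies
\[
\E\bigl(\hat g_D(x)-g\bigr)^2\le7\min\{g^2,\ gL/t\}.
\]
\end{lemma}

\begin{proof}
Write $\hat g=\hat g_D(x)$ and $N_a=\sum_lK(x,a,y_l,b_l)$. Let $a_*$ minimize $h_v(x,\cdot)$, and let $Y_1,\dots,Y_t$ be the summands of $N_{a_*}$. They are i.i.d.\ in $[0,1]$ with mean $g$. We have
\[
(t\hat g)^2\le(N_{a_*}-1)_+^2\le\sum_{l\ne l'}Y_lY_{l'}.
\]
The second inequality is trivial if $N_{a_*}\le1$, and otherwise follows from $(N_{a_*}-1)^2\le N_{a_*}^2-N_{a_*}\le N_{a_*}^2-\sum_lY_l^2$. Thus $\E\hat g^2\le g^2$, and $\E(\hat g-g)^2\le\E\hat g^2+g^2\le2g^2$. This proves the lemma when $tg\le L$.

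Suppose now that $tg>L$. Since $\hat g\le N_{a_*}/t$, we have $\E(\hat g-g)_+^2\le g/t$. In the other direction,
\[
(g-\hat g)_+\le\frac1t+Q,\qquad Q:=\max_a\,(g-N_a/t)_+\le g.
\]
Let $0<u\le g$. Each $N_a/t$ has mean $h\ge g$, and $(h-g+u)^2/h$ is nondecreasing for $h\ge g$. By \eqref{eq:chernoff} and a union bound, $\Pp\{Q\ge u\}\le qe^{-tu^2/(2g)}$. Integration gives $\E Q^2\le2gL/t$. Since $1/t\le g$, we conclude that
\[
\E(\hat g-g)^2\le\frac gt+\frac2{t^2}+\frac{4gL}t\le\frac{7gL}t.\qedhere
\]
\end{proof}

\section*{Declaration of AI usage}
This manuscript, including its proofs, was produced by an AI system. It has not been independently refereed, and it relies on no numerical computation.

\begin{thebibliography}{BCLSV08}
\small

\bibitem[AW09]{AW09}
S.~Aaronson and A.~Wigderson. Algebrization: a new barrier in complexity theory. \emph{ACM Trans. Comput. Theory}, 1, 2009.

\bibitem[AFKK03]{AFKK03}
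N.~Alon, W.~Fernandez de la Vega, R.~Kannan, and M.~Karpinski. Random sampling and approximation of MAX-CSPs. \emph{J. Comput. System Sci.}, 67, 2003.

\bibitem[AK02]{AK02}
N.~Alon and M.~Krivelevich. Testing $k$-colorability. \emph{SIAM J. Discrete Math.}, 15, 2002.

\bibitem[AS03]{AS03}
N.~Alon and A.~Shapira. Testing satisfiability. \emph{J. Algorithms}, 47, 2003.

\bibitem[AAV18]{AAV18}
A.~Asadi, E.~Abbe, and S.~Verd\'u. Chaining mutual information and tightening generalization bounds. In \emph{NeurIPS}, 2018.

\bibitem[BHHS11]{BHHS11}
B.~Barak, M.~Hardt, T.~Holenstein, and D.~Steurer. Subsampling mathematical relaxations and average-case complexity. In \emph{SODA}, 2011.

\bibitem[BS23]{BS23}
E.~Blais and C.~Seth. Testing graph properties with the container method. In \emph{FOCS}, 2023.

\bibitem[BS24]{BS24}
E.~Blais and C.~Seth. New graph and hypergraph container lemmas with applications in property testing. In \emph{STOC}, 2024.

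\bibitem[BL10]{BL10}
A.~Bogdanov and F.~Li. A better tester for bipartiteness? arXiv preprint, 2010.

\bibitem[BT04]{BT04}
A.~Bogdanov and L.~Trevisan. Lower bounds for testing bipartiteness in dense graphs. In \emph{CCC}, 2004.

\bibitem[BCLSV08]{BCLSV08}
C.~Borgs, J.~Chayes, L.~Lov\'asz, V.~T.~S\'os, and K.~Vesztergombi. Convergent sequences of dense graphs I: subgraph frequencies, metric properties and testing. \emph{Adv. Math.}, 219, 2008.

\bibitem[BLM13]{BLM13}
S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem[CCMT14]{CCMT14}
A.~Chakrabarti, G.~Cormode, A.~McGregor, and J.~Thaler. Annotations in data streams. \emph{ACM Trans. Algorithms}, 11, 2014.

\bibitem[CGM21]{CGM21}
M.~Cryan, H.~Guo, and G.~Mousa. Modified log-Sobolev inequalities for strongly log-concave distributions. \emph{Ann. Probab.}, 49, 2021.

\bibitem[dlP92]{dlP92}
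V.~H.~de la Pe\~na. Decoupling and Khintchine's inequalities for $U$-statistics. \emph{Ann. Probab.}, 20, 1992.

\bibitem[FS02]{FS02}
U.~Feige and G.~Schechtman. On the optimality of the random hyperplane rounding technique for MAX CUT. \emph{Random Structures Algorithms}, 20, 2002.

\bibitem[GGR98]{GGR98}
O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{J. ACM}, 45, 1998.

\bibitem[GR10]{GR10}
M.~Gonen and D.~Ron. On the benefits of adaptivity in property testing of dense graphs. \emph{Algorithmica}, 58, 2010.

\bibitem[Hoe48]{Hoe48}
W.~Hoeffding. A class of statistics with asymptotically normal distribution. \emph{Ann. Math. Statist.}, 19, 1948.

\bibitem[Hoe63]{Hoe63}
W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58, 1963.

\bibitem[KRM25]{KRM25}
C.~Kaushik, J.~Romberg, and V.~Muthukumar. A general technique for approximating high-dimensional empirical kernel matrices. arXiv preprint, 2025.

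\bibitem[LRS15]{LRS15}
T.~Liang, A.~Rakhlin, and K.~Sridharan. Learning with square loss: localization through offset Rademacher complexity. In \emph{COLT}, 2015.

\bibitem[Lov12]{Lov12}
L.~Lov\'asz. \emph{Large Networks and Graph Limits}. American Mathematical Society, 2012.

\bibitem[MM26]{MM26}
C.~Mao and V.~Muthukumar. Recovery of latent inner products from an anisotropic Gaussian random geometric graph. arXiv preprint, July 2026.

\bibitem[MS08]{MS08}
C.~Mathieu and W.~Schudy. Yet another algorithm for dense max cut: go greedy. In \emph{SODA}, 2008.

\bibitem[RT12]{RT12}
P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.

\bibitem[RYH97]{RYH97}
J.~R.~Roche, R.~W.~Yeung, and K.~P.~Hau. Symmetrical multilevel diversity coding. \emph{IEEE Trans. Inform. Theory}, 43, 1997.

\bibitem[RV07]{RV07}
M.~Rudelson and R.~Vershynin. Sampling from large matrices: an approach through geometric functional analysis. \emph{J. ACM}, 54, 2007.

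\bibitem[Set25]{Set25}
C.~Seth. A tolerant independent set tester. In \emph{STOC}, 2025.

\bibitem[Soh12]{Soh12}
C.~Sohler. Almost optimal canonical property testers for satisfiability. In \emph{FOCS}, 2012.

\bibitem[SZ20]{SZ20}
T.~Steinke and L.~Zakynthinou. Reasoning about generalization via conditional mutual information. In \emph{COLT}, 2020.

\bibitem[Ver18]{Ver18}
R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
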